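\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathbb O}
\newcommand{\Or}{\mathcal O}
\newcommand{\Fl}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\CC}{CC}
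\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[Limit formulas for nilpotent orbital integrals]
{Limit formulas for nilpotent orbital integrals\\ on a real reductive Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the canonical measure on any nilpotent orbit in a real reductive Lie algebra is the limit, taken within a single chamber, of a derivative of the regular semisimple orbital integral. The derivative is given by a polynomial in the Springer representation of the orbit. This solves a problem posed by Rossmann and extends Harish-Chandra's limit formula to all adjoint orbits. For the isometry groups of hermitian and skew-hermitian forms we find the chamber, the polynomial and the constant explicitly, by moving orbital integrals through the symplectic spaces of a chain of dual pairs.
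\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a real reductive group with Lie algebra $\g$. Every adjoint orbit $\Or\subseteq\g$ is a symplectic manifold, so it carries a canonical measure $\mu_\Or$. For a regular semisimple element $x$ we write $\mu_x=\mu_{G.x}$. By a chamber we mean a connected component of the regular set of a Cartan subalgebra. Let $C$ be a chamber in a fundamental Cartan subalgebra and let $\pi$ be the product of the positive roots. Harish-Chandra's limit formula, on which his proof of the Plancherel theorem rests, says that $\partial(\pi)\mu_x$ tends to a non-zero multiple of the Dirac measure as $x\to0$ in $C$.

The Dirac measure is the canonical measure on the zero orbit, and $\pi$ spans the Springer representation of that orbit. Rossmann \cite{Ro90} posed the problem of finding a formula of the same kind for an arbitrary nilpotent orbit $\Or$:
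\begin{equation}\label{eq:problem}
\lim_{C\ni x\to0}\partial(P)\mu_x=c\,\mu_\Or,\qquad c\ne0 .
\end{equation}
Here $C$ is a chamber in some Cartan subalgebra and $P$ is a polynomial in the Springer representation of $\Or$. Such a formula reduces questions about $\mu_\Or$, for instance the computation of its Fourier transform, to the regular semisimple case. It is also needed in the theory of dual pairs: the estimates of McKee, Pasquale and Przebinda \cite{MPP} for orbital integrals on the symplectic space depend on \eqref{eq:problem} for the minimal orbits in $\mathfrak{sp}_{2n}(\R)$.

Formula \eqref{eq:problem} is known in a number of cases. Rao proved it for the even orbits; see \cite{Bo08a,Ha}. Barbasch \cite{Ba} treated real rank one. The complex groups are due to Barbasch and Vogan \cite{BV} and to Hotta and Kashiwara \cite{HK}. Rossmann \cite[Theorem 5.3]{Ro90} obtained it under an additional hypothesis, which asks for a regular orbit whose asymptotic cone contains $\Or$ and no other real form of the same complex orbit. Bo\v zi\v cevi\'c proved it for the leading orbits in the wave front sets of the modules $A_\fq(\lambda)$ \cite{Bo02}, for groups with one conjugacy class of Cartan subgroups \cite{Bo08b}, and for the orbits in the wave front set of a holomorphic discrete series \cite{Bo21}. For $\mathrm{GL}_n(\R)$ see Harris \cite{Ha}.

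The obstacle in general is that a complex orbit has several real forms. By Rossmann's theory, the left hand side of \eqref{eq:problem} is a linear combination of their measures, and each of these measures is a sum of such limits over several chambers. What has been missing is a way to isolate one real form in one chamber.

Our main result, Theorem \ref{thm:main}, states that \eqref{eq:problem} holds for every nilpotent orbit of every real reductive group. By descent, there is such a formula for every adjoint orbit (Corollary \ref{cor:all}).

For the groups $\mathrm O_{p,q}$, $\mathrm{Sp}_{2n}(\R)$, $\mathrm U_{p,q}$, $\mathrm{Sp}_{p,q}$ and $\mathrm O^*_{2n}$ the formula is explicit (Theorem \ref{thm:explicit}). The polynomial is a product of linear forms, with one group of factors for each column of the Young diagram. The proof is an induction along a chain of dual pairs, in which the two moment maps carry a limit formula from the smaller member to the larger one. Regular orbits are lifted through the almost semisimple elements of \cite{MPP}, and the minimal symplectic orbit enters for the same reason as it does there. The chain of dual pairs goes back to Kraft and Procesi \cite{KP}; see \cite{DKP} for the real case. Nilpotent orbital integrals and Springer representations were previously compared across a dual pair in \cite{Pr} and \cite{AKP}.

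For the exceptional Lie algebras we use Harish-Chandra's jump relations. In a root subsystem of type $A_2$ they force the limits in one chamber to be among the limits in an adjacent chamber. For five real forms of type $E$ it follows that one chamber serves all nilpotent orbits at once (Proposition \ref{pro:top}). The forms FI, EV and EVII need more work, and there we first reduce to the birationally rigid orbits by means of the results of Schmid and Vilonen \cite{SV00}. This part relies on the published tables of nilpotent orbits and Springer representations. It proves that $P$ exists but does not give $P$ in closed form.

Section \ref{sec:prelim} contains the notation and the facts we need about semisimple orbital integrals. In section \ref{sec:cycles} we recall the link with characteristic cycles and deal with the birationally induced orbits. The explicit formula is proved in section \ref{sec:pairs}, and the jump relations are exploited in section \ref{sec:jump}. The pieces are put together in section \ref{sec:main}. Two case-by-case verifications are deferred to Appendices A and B.

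\section{Semisimple orbital integrals near a singular point}\label{sec:prelim}

Throughout, $G$ is an open subgroup of the group of real points of a reductive algebraic group, which need not be connected. Its identity component is $G^0$. We identify $\g$ with $\g^*$ by an invariant non-degenerate symmetric form $B$. Thus a polynomial $P$ on a Cartan subalgebra $\h$ defines a constant coefficient operator $\partial(P)$. The Weyl group of $(\g_\C,\h_\C)$ is $W$, and $W(G,\h)$ is the real Weyl group.

If $\Or$ has dimension $2m$ and symplectic form $\omega$, then $\mu_\Or=|\omega^m|/((2\pi)^m m!)$. We put $\hat\mu_\Or(X)=\int e^{iB(y,X)}\,d\mu_\Or(y)$. For disconnected $G$ the stabilizer of a regular $x\in\h$ may jump along finitely many proper subspaces; there we define $\mu_x$ by continuity.

Let $C\subseteq\h$ be a chamber and $\phi$ a Schwartz function on $\g$. By \cite{HC57}, \cite[Part I, \S3]{Va}, the function $x\mapsto\mu_x(\phi)$ is smooth on $C$ and all its derivatives extend continuously to $\overline C$. Set
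\[
\Lambda_C(P)=\lim_{C\ni x\to0}\partial(P)\mu_x .
\]
Because of the continuity on $\overline C$, this limit may be computed in any open subcone of $C$, and it may be computed in stages. We use this without comment.

Let $\OO\subseteq\g_\C$ be a nilpotent orbit of the connected adjoint group and let $d(\OO)$ be the dimension of its Springer fibers. We normalize the Springer correspondence so that the zero orbit gives $\sgn$. The representation of $W$ attached to $\OO$ and the trivial local system occurs once in the polynomials of degree $d(\OO)$ on $\h$ and does not occur in lower degree \cite{BM}. We denote this space of polynomials by $\sigma_\OO$. By \cite{LS}, if $\OO$ is induced from an orbit $\OO_L$ in a Levi subalgebra containing $\h$, then
\begin{equation}\label{eq:LS}
d(\OO_L)=d(\OO),\qquad \sigma_{\OO_L}\subseteq\sigma_\OO .
\end{equation}
For $e\in\g\cap\OO$ we say that $G.e$ \emph{has a limit formula} if $\Lambda_C(P)=c\,\mu_{G.e}$ for some chamber $C$, some $P\in\sigma_\OO$ and some $c\neq0$. If $G^0.e$ has one, then summation over $G/G^0$ gives one for $G.e$, with the same $C$ and $P$.

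In the next theorem, and later, $\doteq$ means equality up to a power of $i$.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(a)] {\rm(Harish-Chandra \cite{HC64}; see \cite[Theorem 2.1]{Ha} for the constant.)} If $\h$ is fundamental, then $\Lambda_C(\pi)\doteq|W(G,\h)|\,\delta_0$.
\item[(b)] {\rm(Rossmann \cite{Ro78}.)} If $G$ is connected and $\ft$ is a compact Cartan subalgebra, then for regular $x,X\in\ft$,
\[
\pi(X)\hat\mu_x(X)=\pm\sum_{w\in W(G,\ft)}\sgn(w)\,e^{iB(wx,X)} .
\]
The sign depends only on the chamber of $x$.
\item[(c)] {\rm(Rao; see \cite{Bo08a}, \cite[\S5]{Ha}.)} Every even nilpotent orbit has a limit formula.
\end{enumerate}
\end{thm}

We also need Harish-Chandra's descent, in a form which keeps track of the canonical measures.

\begin{lem}\label{lem:descent}
Let $s\in\g$ be semisimple, let $Z=G^s$ with Lie algebra $\fz$, and let $n\in\fz$ be nilpotent. Suppose that $\sum_j\Lambda_{C_j}(P_j)=c\,\mu_{Z.n}$ on $\fz$, where the $C_j$ are chambers for $Z$. Let $\tilde C_j$ be the chamber for $G$ which contains $s+y$ for all small $y\in C_j$. Then
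\[
\sum_j\ \lim_{\tilde C_j\ni x\to s}\partial(P_j)\mu_x=c\,\mu_{G.(s+n)} .
\]
\end{lem}

\begin{proof}
Let $\phi\in C_c^\infty(\g)$ and put $J(y)=|\det(\ad y)_{\g/\fz}|^{1/2}$. On a small $Z$-invariant open neighborhood $U\subseteq\fz$ of $s$ the function $J$ is bounded away from zero and $G^x\subseteq Z$. For $x\in U$ the tangent space to $G.x$ at $x$ is the symplectic direct sum of the tangent space to $Z.x$ and of $\fz^\perp$ with the form $B(x,[\cdot,\cdot])$. Hence, for an invariant measure on $G/Z$ which does not depend on $x$,
\[
\mu_{G.x}(\phi)=\int_{G/Z}\int_{Z.x}J(y)\,\phi(g.y)\,d\mu_{Z.x}(y)\,d(gZ).
\]
By Harish-Chandra's compactness lemma \cite[Part I]{Va}, if $U$ is small then the integrand vanishes outside a fixed compact subset of $G/Z$. Choose $\beta\in C_c^\infty(G)$ with $\int_Z\beta(gz)\,dz=1$ on that set. The function $J(y)\int_G\beta(g)\phi(g.y)\,dg$ agrees on $U$ with some $\psi\in C_c^\infty(\fz)$, and $\mu_{G.x}(\phi)=\mu_{Z.x}(\psi)$ for all $x\in U$. Since $s+n\in U$, it remains to apply the hypothesis to $\psi(s+\cdot)$.
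\end{proof}

\section{Characteristic cycles and induced orbits}\label{sec:cycles}

In this section $G$ is connected. Let $\theta$ be a Cartan involution, let $\g_\C=\fk\oplus\fp$ be the complexified Cartan decomposition, and let $K$ be the connected complex group with Lie algebra $\fk$. The Kostant--Sekiguchi correspondence matches the nilpotent $G$-orbits in $\g$ with the nilpotent $K$-orbits in $\fp$. We call matched orbits partners.

Let $\Fl$ be the flag variety of $\g_\C$ and $\E$ the space of $K$-invariant complex valued functions on $\Fl$. The characteristic cycle map $\CC$ is an isomorphism of $\E$ onto the span of the conormal varieties of the $K$-orbits. Let $Y(f)\subseteq\fp$ be the image of the support of $\CC(f)$ under the moment map. For a closed $K$-stable set $Y$ put $\E(Y)=\{f:Y(f)\subseteq Y\}$.

The group $W$ acts on $\E$. A simple reflection acts by $sf=f-\pr_s^*\pr_{s*}f$, where $\pr_s$ is the corresponding $\mathbb P^1$-fibration of $\Fl$ and $\pr_{s*}$ is integration with respect to the Euler characteristic. Below, $\lambda$ runs over the universal Cartan algebra. A Borel subalgebra containing $\h$ identifies the universal Cartan algebra with $\h_\C$.

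\begin{thm}[Rossmann, Tanisaki, Schmid--Vilonen]\label{thm:cycles}
Let $\xi\in\OO\cap\fp$ and let $\Or$ be the partner of $K.\xi$.
\begin{enumerate}
\item[(a)] Each $\E(Y)$ is a $W$-submodule. The quotient $\E(\overline{K.\xi})/\E(\overline{K.\xi}\setminus K.\xi)$ is the module of $K^\xi$-invariants in the top homology of the Springer fiber of $\xi$. In particular it contains $\sigma_\OO$ once and contains no $\sigma_{\OO'}$ with $\OO'\ne\OO$.
\item[(b)] There is a linear map $f\mapsto\Theta_f$ from $\E$ to the entire families $\Theta_f(\lambda)$ of invariant distributions on $\g$, with $\Theta_{wf}(w\lambda)=\Theta_f(\lambda)$. For every chamber $C$ there is an $f$ such that $\Theta_f(x)=\hat\mu_x$ for $x\in C$. If $\fb$ is a $\theta$-stable Borel subalgebra, then the characteristic function of the closed orbit $K.\fb$ has this property for the chamber determined by $\fb$ in a fundamental Cartan subalgebra.
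\item[(c)] If $Y(f)\subseteq\overline{K.\xi}$, then the term of degree $d(\OO)$ in the Taylor series of $\Theta_f$ at $\lambda=0$ equals $m_f(\lambda)\hat\mu_\Or$ with $m_f\in\sigma_\OO$. If $\pm\CC(f)$ is a single conormal variety and $Y(f)=\overline{K.\xi}$, then $m_f\ne0$.
\end{enumerate}
\end{thm}

For (a) see \cite{Ta} and \cite[\S3]{Ro90}. The family $\Theta_f$ is the coherent family of virtual characters defined by $f$, read on the Lie algebra. It is Rossmann's integral \cite{Ro90,SV98} over the image of $\CC(f)$ under the map of \cite[Theorem 3.7]{SV00}. Part (c) is the main computation of \cite[\S\S5--7]{SV00}. Up to a constant, $m_f(\lambda)$ is the integral of $c_1(\lambda)^{d(\OO)}$ over the fiber of $\CC(f)$ at $\xi$. Bo\v zi\v cevi\'c \cite{Bo02} introduced this combination of results into the study of limit formulas.

\begin{lem}\label{lem:generate}
The characteristic functions of the closed $K$-orbits generate the $W$-module $\E$.
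\end{lem}

\begin{proof}
If an orbit $Q$ is not closed, there are a simple reflection $s$ and an orbit $Q'$ of dimension $\dim Q-1$ such that $Q$ is open in $\pr_s^{-1}\pr_s(Q')$; see \cite{RS}. Then $(1-s)1_{Q'}$ is equal to $1_Q$ or $2\cdot1_Q$ modulo functions supported on orbits of smaller dimension.
\end{proof}

Let $M=M(\OO)$ be the span of the measures $\mu_\Or$, where $\Or$ runs over the real forms of $\OO$, that is, over the $G$-orbits in $\OO\cap\g$. Put $M_C=\Lambda_C(\sigma_\OO)$. The following consequence is essentially in \cite{Ro90}.

\begin{cor}\label{cor:M}
For every chamber $C$ we have $M_C\subseteq M$. Moreover $M=\sum_CM_C$, with the sum over the chambers of a fundamental Cartan subalgebra. If such a $C$ is determined by a $\theta$-stable Borel subalgebra with nilradical $\fn$, then $M_C$ involves only orbits whose partners lie in $K.(\fn\cap\fp)$.
\end{cor}

\begin{proof}
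The pairing $(P,f)\mapsto\partial(P)\Theta_f(0)$ is $W$-invariant. So for $P\in\sigma_\OO$ it depends only on the $\sigma_\OO$-isotypic component of $f$. By Theorem \ref{thm:cycles}(a), this component lies in the sum of the spaces $\E(\overline{K.\xi})$ with $\xi\in Y(f)\cap\OO$. Parts (b) and (c) now give the first and the last assertion.

By (a), every $\overline{K.\xi}$ is the image of a conormal variety. So by (c) every $\hat\mu_\Or$ is a value of the pairing with $P\in\sigma_\OO$. Lemma \ref{lem:generate} then gives the second assertion.
\end{proof}

In particular, if $\OO$ has only one real form, then this real form has a limit formula.

Recall that $\OO$ is \emph{birationally induced} if there are a proper parabolic subalgebra $\fq=\fl_\C\oplus\fu$ and a nilpotent orbit $\OO_L\subseteq\fl_\C$ such that the natural map from $G_\C\times_Q(\overline{\OO_L}+\fu)$ to $\g_\C$ is birational onto $\overline\OO$. Here $Q$ is the normalizer of $\fq$ in the adjoint group $G_\C$. Otherwise $\OO$ is \emph{birationally rigid}.

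\begin{pro}\label{pro:induced}
Suppose that $\g$ is semisimple with a compact Cartan subalgebra $\ft$, and that every nilpotent orbit in a reductive Lie algebra of smaller semisimple rank has a limit formula. Then so does every real form $\Or$ of a birationally induced orbit $\OO\subseteq\g_\C$.
\end{pro}

\begin{proof}
Let $K.\xi$ be the partner of $\Or$. The birational map is equivariant, hence bijective over $\OO$. So $\xi$ determines a unique conjugate of $\fq$, which we may take to be $\fq$, with $\xi\in\OO_L+\fu$. The element $\theta\xi=-\xi$ determines the same parabolic subalgebra. Since $\theta$ is inner, $\theta\fq=\fq$. After conjugation by $K$ we may therefore assume that $\fq$ is defined by an element $z\in\ft$. Then $L=G^z$ is connected, and $\fl$ is its Lie algebra.

Let $\xi_L\in\OO_L\cap\fp$ be the $\fl_\C$-component of $\xi$. The set
\[
Y=K.(\overline{K_L.\xi_L}+\fu\cap\fp)
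\]
is closed and irreducible. It lies in $\overline\OO\cap\fp$, which has dimension $\frac12\dim\OO=\dim K.\xi$. Therefore $Y=\overline{K.\xi}$.

Identify the flag variety of $\fl_\C$ with the set of Borel subalgebras of $\fq$. Its $K$-saturation is a closed smooth subvariety of $\Fl$, fibered over $K.\fq$. A $K_L$-invariant function $f$ on the fiber extends to a function $\tilde f\in\E$ supported on this subvariety. The map $f\mapsto\tilde f$ commutes with the Weyl group $W_L$ and sends characteristic functions of closed orbits to characteristic functions of closed orbits. If $\CC(f)$ is the conormal variety of an orbit $Q_L$, then $\pm\CC(\tilde f)$ is that of $K.Q_L$, and $Y(\tilde f)=K.(Y(f)+\fu\cap\fp)$. Choose such an $f$ with $Y(f)=\overline{K_L.\xi_L}$. Then $Y(\tilde f)=Y$.

By Lemma \ref{lem:generate}, $f=\sum_ja_jw_j1_{Q_j}$ with $w_j\in W_L$ and closed orbits $Q_j$. Hence $\tilde f=\sum_ja_jw_j1_{K.Q_j}$. If $Q_j$ corresponds to the chamber $C_j\subseteq\ft$ for $L$, then $K.Q_j$ corresponds to the chamber $\tilde C_j$ of Lemma \ref{lem:descent}, taken with $s=z$.

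By Theorem \ref{thm:cycles}(c) and \eqref{eq:LS}, $m_f$ and $m_{\tilde f}$ are non-zero and have the same degree. Choose a homogeneous $P$ of this degree which annihilates neither, and apply $\partial(P)$ to $\Theta_f$ and $\Theta_{\tilde f}$ at $\lambda=0$. With $P_j=a_jw_j^{-1}P$ we obtain
\[
\sum_j\Lambda_{C_j}(P_j)=c\,\mu_{L.n}\ \text{ on }\fl,\qquad
\sum_j\Lambda_{\tilde C_j}(P_j)=\tilde c\,\mu_\Or\ \text{ on }\g ,
\]
where $c\tilde c\ne0$ and $L.n$ is the partner of $K_L.\xi_L$. Apply Lemma \ref{lem:descent} to the first identity with $s=tz$, $t>0$, and let $t\to0$. Comparison with the second identity gives
\begin{equation}\label{eq:degenerate}
c\lim_{t\to0^+}\mu_{G.(tz+n)}=\tilde c\,\mu_\Or .
\end{equation}
By assumption $\mu_{L.n}=\Lambda_{C_0}(P_0)$ for one chamber $C_0$ and some $P_0\in\sigma_{\OO_L}$. Lemma \ref{lem:descent} and \eqref{eq:degenerate} give $c\,\Lambda_{\tilde C_0}(P_0)=\tilde c\,\mu_\Or$, and $P_0\in\sigma_\OO$ by \eqref{eq:LS}.
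\end{proof}

\section{Orbital integrals on the symplectic space and an explicit limit formula}\label{sec:pairs}

We begin with a general fact about symplectic reduction.

\begin{lem}\label{lem:reduction}
Let $N$ be a symplectic manifold with commuting Hamiltonian actions of reductive groups $G$ and $G'$, with moment maps $-\tau$ and $\tau'$. Assume that
\begin{enumerate}
\item[(i)] $G'$ acts freely and properly, and the fibers of $\tau$ are the $G'$-orbits;
\item[(ii)] the fibers of $\tau'$ are the $G$-orbits;
\item[(iii)] $\tau$ induces a proper map from $N/G'$ to an open set $\Omega\subseteq\g$.
\end{enumerate}
Then $\tau'(N)$ is open, and the lift $\mathcal L(\Or')=\tau(\tau'^{-1}(\Or'))$ of a $G'$-orbit $\Or'\subseteq\tau'(N)$ is a $G$-orbit. For every $\phi\in C_c^\infty(\Omega)$ there is $\psi\in C_c^\infty(\tau'(N))$ such that
\[
\mu_{\mathcal L(\Or')}(\phi)=\mu_{\Or'}(\psi)\qquad\text{for all }\Or'\subseteq\tau'(N).
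\]
\end{lem}

\begin{proof}
The map $\tau'$ is a submersion by (i), and $\mathcal L(\Or')$ is a single orbit by (ii). The reduced space $\tau'^{-1}(\Or')/G'$ is a homogeneous symplectic $G$-manifold with injective moment map. So $\tau$ carries its Liouville measure to $\mu_{\mathcal L(\Or')}$.

By (iii) there is $\Phi\in C_c^\infty(N)$ with $\int_{G'}\Phi(g'w)\,dg'=\phi(\tau(w))$. Let $dw$ be the Liouville measure of $N$. Let $dy$ be the measure on $\g'=\g'^*$ dual to $dg'$, divided by $(2\pi)^{\dim G'}$. Define $\psi$ by $\tau'_*(\Phi\,dw)=\psi\,dy$. Then
\[
\mu_{\Or'}(\psi)=\int_{N\times\Or'}\Phi(w)\,\delta(\tau'(w)-y)\,dw\,d\mu_{\Or'}(y).
\]
The function $\tau'(w)-y$ is the moment map of $N\times\Or'$, where $\Or'$ has the opposite symplectic form. At a point of its zero set the tangent space is the symplectic direct sum of $\g'\oplus\g'^*$ and the tangent space of the reduced space. Hence the last integral is the integral of $\int_{G'}\Phi(g'w)\,dg'$ over the reduced space, which is $\mu_{\mathcal L(\Or')}(\phi)$.
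\end{proof}

Let $\DD=\R$, $\C$ or $\mathbb H$, with the standard involution. Let $V$ be a non-degenerate hermitian or skew-hermitian space over $\DD$. Denote its full isometry group by $G(V)$ and the Lie algebra by $\g(V)$. We always use $B(X,Y)=-\frac12\tr_\R(XY)$.

Let $V'$ be a space of the opposite kind. For $w\in\sW=\Hom(V,V')$ define $w^*$ by $(wv,v')'=(v,w^*v')$. The form $\tr_\R(w_1^*w_2)$ makes $\sW$ the symplectic space of the dual pair $(G(V),G(V'))$. The moment maps are $-\tau$ and $\tau'$, where
\[
\tau(w)=w^*w,\qquad \tau'(w)=ww^* .
\]
The \emph{descent} of $X\in\g(V)$ is the space $V/\ker X$ with the form $(u,Xv)$, together with the endomorphism induced by $X$. If $V'$ is this space and $w$ is the projection, then $\tau(w)=X$ and $\tau'(w)$ is the induced endomorphism.

Let $\sW^\circ\subseteq\sW$ be the set of surjections. It satisfies the assumptions of Lemma \ref{lem:reduction} with $\Omega=\{X:\rank X\ge\dim V'\}$. Indeed, a surjection $w$ is the same thing as the element $X=w^*w$ together with an isometry from $V/\ker X$ onto $V'$. This gives (i). It also gives (iii), because the isometry class of $V/\ker X$ is locally constant on the set of $X$ of a fixed rank. Condition (ii) is Witt's theorem, applied to the injections $w^*$.

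The next lemma is a version of the description of the almost semisimple elements in \cite[section 4]{MPP}.

\begin{lem}\label{lem:fitting}
Let $w\in\sW^\circ$. Write $V=V^+\oplus V^0$ and $V'=V'^+\oplus V'^0$, so that $\tau(w)$ and $\tau'(w)$ are invertible on the first summands and restrict to nilpotent maps $n$ and $n'$ on the second. Suppose that $y_0=\tau'(w)|_{V'^+}$ lies in a Cartan subalgebra $\h'$ of $\g(V'^+)$. Then $\iota(y)=w^{-1}yw$ is an isometry of $\h'$ onto a Cartan subalgebra of $\g(V^+)$. For $y$ in an open cone containing $y_0$ there is $w_y\in\sW^\circ$, continuous in $y$, such that
\[
w_{y_0}=w,\qquad\tau'(w_y)=y+n',\qquad \tau(w_y)=\iota(y)+n .
\]
\end{lem}

\begin{proof}
Both decompositions are orthogonal. The map $w$ sends $V^0$ onto $V'^0$ and sends $V^+$ isomorphically onto $V'^+$. On $V'^+$ we have $w^*=w^{-1}y_0$. Since $y$ commutes with $y_0$, it follows that $\iota(y)^*=-\iota(y)$. The algebras $\g(V^+)$ and $\g(V'^+)$ have the same rank, which proves the first claim.

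The operator $yy_0^{-1}$ is self-adjoint. When its spectrum lies in the open right half plane, let $a_y$ be its principal square root, extended by the identity on $V'^0$. Then $w_y=a_yw$ has the stated properties.
\end{proof}

Call $y\in\g(V')$ \emph{generic} if it is regular semisimple and its kernel is as small as possible. The kernel is then zero, unless $V'$ is an odd dimensional orthogonal space, in which case it is a line. Suppose that $\tau'(w)$ is generic. Then $n=0$ in the first case. In the second case $n$ has rank one, so it lies in one of the two minimal orbits of $\g(V^0)\cong\mathfrak{sp}_{2r}(\R)$.

Apart from the constant, the following is \cite[Corollary 5.4]{Ro90} combined with \cite[Appendix A]{MPP}.

\begin{lem}\label{lem:minimal}
Let $n\in\mathfrak{sp}_{2r}(\R)$ have rank one and let $\Or$ be its orbit. Let $D$ be a chamber of elements $x$ for which the form $(v,xv)$ is definite, with the same sign as $(v,nv)$. Let $\pi^{short}$ be the product of the positive short roots. Then $\Lambda_D(\pi^{short})\doteq2^{1-r}r!\,\mu_\Or$.
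\end{lem}

\begin{proof}
The polynomial $\pi^{short}$ spans the Springer representation of the minimal orbit. By Corollary \ref{cor:M} the limit is a combination of $\mu_\Or$ and $\mu_{-\Or}$. It is supported in the semidefinite cone containing $n$, so $\mu_{-\Or}$ does not occur.

Let $X\in D$ have eigenvalues $\pm it_1,\dots,\pm it_r$. By Theorem \ref{thm:known}(b) the Fourier transform of the limit at $X$ is $\doteq r!/\prod_a2t_a$. On the other hand $\Or=(\R^{2r}\setminus0)/\{\pm1\}$ as a symplectic manifold, and a Gaussian integral gives $\hat\mu_\Or(X)\doteq1/(2\prod_at_a)$.
\end{proof}

Now let $e\in\g(V)$ be nilpotent. Put $(V_1,e_1)=(V,e)$, let $(V_{j+1},e_{j+1})$ be the descent of $e_j$, and let $k$ be minimal with $V_{k+1}=0$. Each descent removes the first column of the Young diagram. Let $\sW_j=\Hom(V_j,V_{j+1})$.

We construct a Cartan subalgebra $\h_j\subseteq\g(V_j)$ and a chamber $C_j\subseteq\h_j$ by descending induction, starting from $C_{k+1}=\h_{k+1}=0$. Choose $w\in\sW_j^\circ$ such that $y_0=\tau'(w)$ is a generic element of $C_{j+1}$. (The proof of Theorem \ref{thm:explicit} shows that this is possible.) Lemma \ref{lem:fitting} provides $V_j=V_j^+\oplus V_j^0$, the map $\iota$, and a nilpotent $n_j\in\g(V_j^0)$. Let $\fc_j$ be a fundamental Cartan subalgebra of $\g(V_j^0)$ and let $r_j=\dim\fc_j$. Define a chamber $D_j\subseteq\fc_j$, a polynomial $P_j$ on $\fc_j$ and a number $\kappa_j$ as follows.
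\begin{itemize}
\item If $n_j=0$, then $D_j$ is arbitrary, $P_j$ is the product of the positive roots of $\g(V_j^0)$, and $\kappa_j=|W(G(V_j^0),\fc_j)|$.
\item If $n_j\ne0$, that is, if $V_{j+1}$ is orthogonal of odd dimension, then $D_j$ is definite with the sign of $n_j$, $P_j=\pi^{short}$, and $\kappa_j=2^{1-r_j}r_j!$.
\end{itemize}
Put $\h_j=\iota(\h_{j+1})\oplus\fc_j$, and let $C_j$ be the chamber containing $\iota(y_0)+b$ for small $b\in D_j$. Using the maps $\iota$ we write $\h_1=\fc_1\oplus\dots\oplus\fc_k$.

Let $t_1,t_2,\dots$ be the usual eigenvalue coordinates on $\h_{1,\C}$. Let $\Sigma(e)$ be the sum of the spaces $\sigma_\OO$ over the complex orbits with the Jordan type of $e$. There are two such orbits in the very even case and one otherwise.

\begin{lem}\label{lem:springer}
The translates of $P_1\cdots P_k$ under the permutations of the $t_a$, and also under the sign changes if $\DD\ne\C$, span $\Sigma(e)$.
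\end{lem}

\begin{proof}
This is the Springer correspondence for the classical groups, read by columns. For $\DD=\C$ the product is the Specht polynomial of the Young diagram of $e$.

Otherwise $P_j$ is a multiple of $\prod_{a<b}(t_a^2-t_b^2)$ or of $\prod_at_a\prod_{a<b}(t_a^2-t_b^2)$, in $r_j$ variables. Form two diagrams $(\xi,\eta)$, putting a column of length $r_j$ in $\xi$ in the first case and in $\eta$ in the second. The translates span the representation $(\xi,\eta)$ of the hyperoctahedral group in its lowest degree \cite[\S11.4]{Ca}.

The rule of \cite[\S13.3]{Ca} obtains the pair attached to a partition $\lambda_1\le\lambda_2\le\cdots$ from the odd and the even numbers among the $\lambda_a+a-1$. It behaves as follows. Adding two first columns $c\ge c'$ to a symplectic diagram adds columns $c'/2$ to $\xi$ and $c/2$ to $\eta$ if $c,c'$ are even. It adds $(c+1)/2$ to $\xi$ and $(c'-1)/2$ to $\eta$ if they are odd. Adding one first column $c$, which yields an orthogonal diagram, adds $c/2$ to $\xi$ if $c$ is even and $(c-1)/2$ to $\eta$ if $c$ is odd. These are exactly the columns $r_j$.
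\end{proof}

\begin{thm}\label{thm:explicit}
For every nilpotent $e\in\g(V)$,
\[
\lim_{C_1\ni x\to0}\partial(P_1P_2\cdots P_k)\,\mu_x\ \doteq\ \kappa_1\kappa_2\cdots\kappa_k\ \mu_{G(V).e}.
\]
\end{thm}

\begin{proof}
We use induction on $k$. The case $k=1$ is Theorem \ref{thm:known}(a). Put $G=G(V_1)$, $G'=G(V_2)$, $P'=P_2\cdots P_k$ and $\kappa'=\kappa_2\cdots\kappa_k$, and assume that $\Lambda_{C_2}(P')\doteq\kappa'\mu_{G'.e_2}$. This distribution does not vanish on the open invariant set $\tau'(\sW_1^\circ)$, which contains $e_2$. So that set meets $C_2$, and the choice of $w$ above is possible.

Let $y$ run through a small open convex cone of generic elements of $C_2$ containing $y_0$. By Lemma \ref{lem:fitting}, the lift of $G'.y$ is $G.(\iota(y)+n_1)$. The lift of $G'.e_2$ is $G.e$. Hence Lemma \ref{lem:reduction} gives
\begin{equation}\label{eq:half}
\lim_{y\to0}\partial(P')\,\mu_{G.(\iota(y)+n_1)}\doteq\kappa'\mu_{G.e}
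\qquad\text{on }\Omega=\{X:\rank X\ge\dim V_2\}.
\end{equation}
The centralizer of $\iota(y)$ is the product of $G(V_1^0)$ and a Cartan subgroup of $G(V_1^+)$. By Lemma \ref{lem:descent}, together with Theorem \ref{thm:known}(a) or Lemma \ref{lem:minimal},
\begin{equation}\label{eq:otherhalf}
\lim_{C_1\ni x\to\iota(y)}\partial(P_1)\mu_x\doteq\kappa_1\,\mu_{G.(\iota(y)+n_1)},
\end{equation}
with a power of $i$ that does not depend on $y$. Equations \eqref{eq:half} and \eqref{eq:otherhalf} prove the theorem on $\Omega$.

By Lemma \ref{lem:springer} and Corollary \ref{cor:M}, $\Lambda_{C_1}(P_1P')$ is a linear combination of canonical measures on orbits with the Jordan type of $e$. All these orbits lie in $\Omega$. So the equality holds on $\g(V)$.
\end{proof}

\begin{rem}
As an example, let $n\ge3$ and let $\Or\subseteq\mathfrak{sp}_{2n}(\R)$ consist of the $e$ with $e^2=0$ for which $(v,ev)$ has signature $(2,1)$. Write the elements of a compact Cartan subalgebra as the quadratic forms $\sum_ax_a(p_a^2+q_a^2)$. The theorem says that, in the chamber $x_1>-x_2>\dots>-x_n>0$,
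\[
\lim_{x\to0}\ \partial_1\prod_{2\le a<b\le n}(\partial_a^2-\partial_b^2)\ \mu_x=\pm\,2^{3-n}(n-1)!\ \mu_\Or .
\]
\end{rem}

The groups $G(V)$ are connected, except for $\mathrm O_{p,q}$. For its identity component one has to follow the orientations through the induction. We do this in Appendix A.

\begin{pro}\label{pro:SO}
Every nilpotent orbit of the identity component of $\mathrm O_{p,q}$ has a limit formula.
\end{pro}

\section{Jump relations on a compact Cartan subalgebra}\label{sec:jump}

Let $G$ be connected and semisimple, with a compact Cartan subalgebra $\ft$. Then $W_K=W(G,\ft)$ is generated by the reflections in the compact roots, and $M_{wC}=M_C$ for $w\in W_K$. Fix $\OO$. Give the chambers signs $\epsilon(C)=\pm1$ so that adjacent chambers have opposite signs, and put
\[
u_C=\epsilon(C)\Lambda_C|_{\sigma_\OO}\ \in\ \Hom(\sigma_\OO,M).
\]
The group $W$ acts on this space through $\sigma_\OO$.

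The function equal to $\epsilon(C)\mu_x(\phi)$ on each $C$ is Harish-Chandra's invariant integral. Near a generic point of a compact wall it is smooth and odd. Across a non-compact wall its normal derivatives of odd order are continuous; see \cite[Part I, \S3]{Va} or \cite{Bou}. Passing to the origin along the wall of a simple root $\alpha$ of $C$, we get
\begin{align}
s_\alpha u_C&=-u_C&&(\alpha\text{ compact}),\label{eq:J1}\\
s_\alpha(u_C-u_{s_\alpha C})&=u_C-u_{s_\alpha C}&&(\alpha\text{ non-compact}).\label{eq:J2}
\end{align}

\begin{lem}\label{lem:A2}
Let $\alpha,\beta$ be simple roots of $C$ joined by a simple edge, with $\alpha$ non-compact and $\beta$ compact. Then $M_C\subseteq M_{s_\alpha C}$.
\end{lem}

\begin{proof}
Let $u$ be the image of $u_C$ in $\Hom(\sigma_\OO,M/M_{s_\alpha C})$. Then $s_\alpha u=u$ by \eqref{eq:J2} and $s_\beta u=-u$ by \eqref{eq:J1}. Hence $u=(s_\alpha s_\beta)^3u=-u$.
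\end{proof}

In the situation of the lemma we call the passage from $C$ to $s_\alpha C$ an \emph{ascent}.

\begin{lem}\label{lem:A3}
Let $\alpha,\beta,\gamma$ be non-compact simple roots of $C$ forming a diagram of type $A_3$, with $\beta$ in the middle. Let $M'\subseteq M$ be a subspace containing $M_{s_\alpha C}$ and $M_{s_\gamma C}$. Then the image $u$ of $u_C$ in $\Hom(\sigma_\OO,M/M')$ is fixed by $s_\alpha$, $s_\gamma$ and $s_\beta s_\alpha s_\gamma s_\beta$.
\end{lem}

\begin{proof}
Identify $s_\alpha,s_\beta,s_\gamma$ with $(12),(23),(34)\in S_4$, and let $v$ be the image of $u_{s_\beta C}$. By \eqref{eq:J2}, $u$ is fixed by $(12)$ and $(34)$. So its isotypic components have the types $[4]$, $[3,1]$, $[2,2]$.

The roots $\alpha+\beta$ and $\beta+\gamma$ are compact and simple for $s_\beta C$. By \eqref{eq:J1}, both $(13)$ and $(24)$ send $v$ to $-v$, so $v$ has no component of type $[3,1]$. As $u-v$ is fixed by $(23)$, the $[3,1]$-component of $u$ is fixed by all of $S_4$ and therefore vanishes. The element $s_\beta s_\alpha s_\gamma s_\beta=(13)(24)$ acts trivially on $[4]$ and on $[2,2]$.
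\end{proof}

Number the simple roots of $E_n$, $n=6,7,8$, so that $\alpha_1,\dots,\alpha_{n-1}$ form a chain and $\alpha_0$ is attached to $\alpha_3$. Write $s_j=s_{\alpha_j}$. To a chamber we attach the unique word $x_1\dots x_n\in\mathbb F_2^n$ such that
\[
\alpha_j\text{ is non-compact}\iff x_j\ne x_{j+1}\ \ (j\ge1),\qquad
\alpha_0\text{ is non-compact}\iff x_1+x_2+x_3=1 .
\]
Crossing a non-compact wall changes the type of each neighboring simple root. (These are the usual moves on Vogan diagrams, see \cite{CH}. Here only the ascents are allowed.)

\begin{pro}\label{pro:top}
If $\g$ is {\rm EII, EIII, EVI, EVIII} or {\rm EIX}, there is a chamber $C_+$ such that $M=M_{C_+}$ for every $\OO$. If $\g$ is {\rm EV} or {\rm EVII}, then $M=M_{C_+}+M_{C_-}$, where $C_+$ has the word $0101010$ or $1110101$ respectively, and $C_-=s_0s_4s_6C_+$.
\end{pro}

\begin{proof}
The following changes of a word are ascents. Here $\{a,b\}=\{0,1\}$.
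\begin{enumerate}
\item[(1)] $aab\to aba$ or $baa\to aba$, in any three consecutive places.
\item[(2)] If $x_1+x_2+x_3=0$ and $x_3\ne x_4$, exchange $x_3$ and $x_4$.
\item[(3)] If $x_1+x_2+x_3=1$ and $x_3=x_4$, add $1$ to each of $x_4,\dots,x_n$.
\end{enumerate}
The weight $m$ of a word is its number of $1$'s. Call a word \emph{spread} if each occurrence of the less frequent letter has the other letter on both sides.

By (1), a double letter slides in both directions, $aaba\leftrightarrow abaa$. It disappears when it meets a double of the other letter, $aabb\to abab$, or a $b$ at an end of the word. Hence, if $2m\ne n$, every word of weight $m$ ascends to a spread word, and by sliding it ascends to any given spread word of weight $m$. If $2m=n$, it ascends to $0101\dots$ or to $1010\dots$. In the second case (2) leads to $100110\dots$, and then (1) leads to $010110\dots$ and finally to $0101\dots01$. So all words of a given weight ascend to one common word.

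We now apply (3) to suitable spread words. The table gives these ascents and their effect on the weight. It also gives the number $N$ of words whose weights occur in each group.
\[
\begin{array}{l|l|l|c|c}
\g&\text{ascents}&\text{weights}&N&|W|/|W_K|\\ \hline
\rm EII&010010\to010101&2\to3&36&36\\
&111111\to111000&6\to3&&\\ \hline
\rm EIII&010000\to010111&1\to4&27&27\\
&111101\to111010&5\to4&&\\ \hline
\rm EV&1111111\to1110000&7\to3&36&72\\ \hline
\rm EVI&0100100\to0101011&2\to4&63&63\\
&1111011\to1110100&6\to4&&\\ \hline
\rm EVII&0100000\to0101111&1\to5&28&56\\ \hline
\rm EVIII&11111111\to11100000&8\to3&135&135\\
&01001010\to01010101&3\to4&&\\
&11110111\to11101000&7\to4&&\\ \hline
\rm EIX&01000000\to01011111&1\to6&120&120\\
&11110101\to11101010&6\to5&&\\
&01001000\to01010111&2\to5&&
\end{array}
\]
Thus the non-zero words fall into $2$, $3$ and $2$ groups for $n=6,7,8$, and all words in a group ascend to one word. These are also the numbers of non-compact real forms with a compact Cartan subalgebra. So each group is the set of words of one real form. The first column is then forced, because $N$ divides $|W|/|W_K|$.

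The quotient of these two numbers counts the $W_K$-orbits of chambers with a given word. When it is $1$, every chamber ascends to a $W_K$-conjugate of one chamber $C_+$. Lemma \ref{lem:A2} and Corollary \ref{cor:M} then give $M=M_{C_+}$.

For EV and EVII the quotient is $2$, and the two words in the statement are spread of weights $3$ and $5$. The chambers $C_+$ and $C_-$ have the same word. They are not $W_K$-conjugate. Indeed, an involution in $W_K$ is a product of reflections in compact roots lying in its $(-1)$-eigenspace, whereas the span of $\alpha_0,\alpha_4,\alpha_6$ contains no compact root. So $M=M_{C_+}+M_{C_-}$.
\end{proof}

The remaining information we need is obtained from \eqref{eq:J1}, \eqref{eq:J2} and Lemma \ref{lem:A3} by inspecting a short list of orbits. This is done in Appendix B.

\begin{pro}\label{pro:rigid}
If $\g$ is {\rm FI, EV} or {\rm EVII} and $\OO$ is birationally rigid, then every real form of $\OO$ has a limit formula.
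\end{pro}

\section{A limit formula for an arbitrary orbit}\label{sec:main}

\begin{thm}\label{thm:main}
Let $G$ be a real reductive group, let $e\in\g$ be nilpotent and let $\OO$ be its complex orbit. There are a Cartan subalgebra $\h\subseteq\g$, a chamber $C\subseteq\h$ and a polynomial $P\in\sigma_\OO$ such that
\[
\lim_{C\ni x\to0}\partial(P)\mu_x=\mu_{G.e}.
\]
\end{thm}

\begin{proof}
We use induction on the semisimple rank. We may assume that $G$ is connected. Limit formulas can be multiplied over direct sums, so we may assume that $\g$ is simple. By Theorem \ref{thm:known}(a) we may assume that it is non-compact.

If $\g$ is $\mathfrak{su}_{p,q}$, $\mathfrak{so}_{p,q}$, $\mathfrak{sp}_{2n}(\R)$, $\mathfrak{sp}_{p,q}$ or $\mathfrak{so}^*_{2n}$, apply Theorem \ref{thm:explicit} and Proposition \ref{pro:SO}. (In the very even case use Theorem \ref{thm:known}(c).)

Suppose that $\g$ is complex, or is one of $\mathfrak{sl}_n(\R)$, $\mathfrak{sl}_n(\mathbb H)$, split $G_2$, FII, EI, EIV. By the classification \cite[Chapter 9]{CM}, \cite{Dj}, a complex orbit with more than one real form is then even. These orbits are the ones with all parts even for $\mathfrak{sl}_n(\R)$, the orbit $G_2(a_1)$ for $G_2$, and the orbits $A_2$, $D_4(a_1)$, $E_6(a_3)$ for EI. So Corollary \ref{cor:M} and Theorem \ref{thm:known}(c) suffice.

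The forms EII, EIII, EVI, EVIII and EIX are covered by Proposition \ref{pro:top}. The forms FI, EV and EVII are covered by Propositions \ref{pro:induced} and \ref{pro:rigid}.
\end{proof}

\begin{cor}\label{cor:all}
Let $X\in\g$ be arbitrary, with semisimple part $s$. There are a Cartan subalgebra $\h$, a chamber $C\subseteq\h$ with $s\in\overline C$ and a polynomial $P$ on $\h$ such that
\[
\lim_{C\ni x\to s}\partial(P)\mu_x=\mu_{G.X}.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to the group $G^s$ and the element $X-s$, and then Lemma \ref{lem:descent}.
\end{proof}

\section*{Appendix A}

We prove Proposition \ref{pro:SO} by induction on $\dim V$. Let $V$ have signature $(p,q)$, let $G=G(V)$, and let $e\ne0$ be nilpotent, with descents $(V_j,e_j)$. As at the end of the proof of Theorem \ref{thm:explicit}, it is enough to obtain the formula with $P\in\Sigma(e)$ on an open set containing all orbits with the Jordan type of $e$.

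The group $G/G^0\cong\{\pm1\}^2$ records the action on the orientations of the maximal positive subspaces and on those of the maximal negative subspaces. A reflection in a positive vector reverses only the former. An oriented positive semidefinite subspace of dimension $p$ orients the maximal positive subspaces by projection.

For $X\in\g$ let $R_X=\im X\cap\ker X$, and let $E_X$ be a complement of $R_X$ in $\ker X$. The space $E_X$ is non-degenerate. The group $\mathrm O(E_X)$ commutes with $X$ and acts trivially on $\im X$. Furthermore $V$ is isometric to the sum of $\im X/R_X$, of $E_X$ and of a split space of dimension $2\dim R_X$.

\medskip
\noindent\underline{Case I: $\dim V_3\le1$.}
Here $e_2$ has rank at most one, so we may take $C_2$ to consist of definite elements. Changing the sign of the form if necessary, we assume that $\im e$ is positive semidefinite, and that $p\le q$ if $V_3=0$. We choose $C_2$ so that $V_1^+$ is positive definite; this is automatic if $V_3\ne0$. Put $m=\dim V_1^+=\rank e\le p$. Formula \eqref{eq:half} holds with $n_1=0$. It suffices to prove it with $G$ replaced by $G^0$, because \eqref{eq:otherhalf} holds for $G^0$ with another non-zero constant.

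If $V_3=0$ and $E_e=0$, then $e$ is even and Theorem \ref{thm:known}(c) applies. Otherwise $G^e$ contains an element which reverses only the negative orientation. If $V_3=0$, take a reflection in a negative vector of $E_e$. If $V_3\neq0$, take $-1$ on the Jordan block of size $3$, which has signature $(2,1)$. The centralizer of $\iota(y)$ contains such an element too, because $V_1^0$ has signature $(p-m,q)$.

If $m<p$, then $E_e$ and $V_1^0$ contain positive vectors. So the orbits in \eqref{eq:half} are already $G^0$-orbits.

If $m=p$, consider the set of all $X$ of rank $p$ with positive semidefinite image. It is closed in $\Omega$. The image of such an $X$ is oriented by the symplectic form of the descent. This splits the set into two closed halves, and each half meets $G.e$ and $G.\iota(y)$ in one $G^0$-orbit. After conjugating $\iota$ we may assume that $e$ and the $\iota(y)$ lie in the same half. Now multiply \eqref{eq:half} by a smooth function on $\Omega$ which is $1$ on this half and $0$ on the other.

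\medskip
\noindent\underline{Case II: $\dim V_3\ge2$.}
Consider the symplectic reduction
\[
N=\{(w_1,w_2)\in\sW_1^\circ\times\sW_2^\circ:\ w_1w_1^*=w_2^*w_2\}/G(V_2),
\qquad \tau=w_1^*w_1,\quad\tau'=w_2w_2^* .
\]
The properties of $\sW_1^\circ$ and $\sW_2^\circ$ show that $N$ satisfies the assumptions of Lemma \ref{lem:reduction} for the groups $G$, $G(V_3)$ and the set
\[
\Omega=\{X:\ \rank X\ge\dim V_2,\ \rank X^2\ge\dim V_3\}.
\]
Let $N_1$ be the connected component of the point defined by $e$, and let $G'$ be the stabilizer of $N_1$ in $G(V_3)$. We claim that $(N_1,G^0,G')$ satisfies the assumptions as well. Only (ii) needs proof.

A point of $N$ over $X$ is fixed by $\mathrm O(E_X)$, and the signature of $E_X$ is constant on $N$. So we must show that an element $g\in G$ which preserves $N_1$ lies in $G^0\,\mathrm O(E_X)$. Suppose that $E_X$ has no positive vectors. We have $(w_1^*u,w_1^*v)=-(w_2u,w_2v)$ for $u,v\in V_2$. Fix a maximal negative subspace $F\subseteq V_3$ and orientations of $V_2$ and $V_3/F$. Then $w_1^*(w_2^{-1}F)$ is an oriented positive semidefinite subspace of dimension $p$. It depends continuously and $G$-equivariantly on the point of $N$. Hence $g$ preserves the positive orientation. The same argument applies with the signs exchanged, and the claim follows.

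By induction, $G'.e_3$ has a limit formula with a chamber $C'$ and a polynomial $P'\in\Sigma(e_3)$. As before, $\tau'(N_1)$ contains a generic element of $C'$. Apply Lemma \ref{lem:fitting} first to $w_2$ and then to $w_1$. For $y$ in an open subcone of $C'$ we find that the lift of $G'.y$ through $N_1$ is $G^0.(\iota(y)+n)$. Here $n$ is a nilpotent element of $\g(U)$, where $U=\ker\iota(y)$, and the second descent of $n$ is the space $\ker y$, of dimension at most one. Lemma \ref{lem:reduction} gives
\[
\lim_{y\to0}\partial(P')\,\mu_{G^0.(\iota(y)+n)}=c\,\mu_{G^0.e}\quad\text{on }\Omega,\qquad c\ne0 .
\]
By Case I, or by Theorem \ref{thm:known}(a) if $n=0$, the orbit $G(U)^0.n$ has a limit formula with some $P''\in\Sigma(n)$. Lemma \ref{lem:descent} now gives the required formula on $\Omega$, with the polynomial $P''P'$. The first two factors attached to $n$ in Lemma \ref{lem:springer} are the same as those attached to $e$, and the third is constant. So $P''P'\in\Sigma(e)$. \qed

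\section*{Appendix B}

We prove Proposition \ref{pro:rigid}. We may assume that $\OO\ne0$. By \cite[Proposition 3.1]{Fu}, the birationally rigid orbits in $F_4$ and $E_7$ are the rigid orbits, listed in \cite{dGE}, together with $A_2+A_1$ and $A_4+A_1$ in $E_7$. We take the real forms from \cite{Dj} and the Springer representations from \cite[\S13.3]{Ca}.

Let $b'$ be the lowest degree in which $\sigma_\OO\otimes\sgn$ occurs in the polynomials on $\ft$. If $\sigma_\OO$ has a non-zero vector fixed by $m$ distinct reflections, then $b'\ge m$, because the corresponding polynomial is divisible by $m$ roots. The values we need are these:
\[
\begin{array}{c|cc|ccccc}
&\multicolumn{2}{c|}{F_4}&\multicolumn{5}{c}{E_7}\\
\OO&\tilde A_1&A_1+\tilde A_1&A_1&2A_1&(3A_1)'&A_2+A_1&A_2+2A_1\\ \hline
\sigma_\OO&\phi_{4,13}&\phi_{9,10}&\phi_{7,46}&\phi_{27,37}&\phi_{35,31}&\phi_{120,25}&\phi_{189,22}\\
b'&1&2&1&2&4&4&5
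\end{array}
\]

\medskip
\noindent\underline{Case FI.}
The rigid orbits $A_1$, $A_2+\tilde A_1$ and $\tilde A_2+A_1$ have one real form each. This leaves the two orbits in the table.

Let $\alpha_1,\dots,\alpha_4$ be the chain of simple roots, with $\alpha_1,\alpha_2$ long. Record a chamber by $c_1c_2c_3c_4$, where $c_j=1$ means that $\alpha_j$ is non-compact. The $12$ classes of chambers modulo $W_K$ correspond to the $12$ sequences with $c_1c_2\ne00$. Crossing the non-compact wall $\alpha_1$ changes $c_2$. The wall $\alpha_2$ changes $c_1$ and $c_3$, the wall $\alpha_3$ changes $c_4$, and the wall $\alpha_4$ changes $c_3$. By Lemma \ref{lem:A2} every chamber ascends to $1111$ or to $1100$.

Let $u$ be the image of $u_{1100}$ in $\Hom(\sigma_\OO,M/M_{1111})$. The wall $\alpha_2$ leads from $1100$ to $0110$, and $0110\to0111\to1101\to1111$ are ascents. So $s_2u=u$ by \eqref{eq:J2}, while $s_3u=s_4u=-u$ by \eqref{eq:J1}. Thus $W(C_3)$ acts on $u$ by a character which is trivial on its three long reflections. Since $b'<3$, we get $u=0$. Hence $M=M_{1111}$.

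\medskip
\noindent\underline{Cases EV and EVII: common part.}
Let $u$ be the image of $u_{C_+}$ in $\Hom(\sigma_\OO,M/M_{C_-})$. If $u=0$, then $M=M_{C_-}$ by Proposition \ref{pro:top}, and we are done.

The simple roots $\alpha_0,\alpha_3,\alpha_4,\alpha_5,\alpha_6$ of $C_+$ are non-compact. Each of the chambers $s_0C_+$, $s_4C_+$, $s_6C_+$ ascends to $C_-$: cross the walls $(\alpha_4,\alpha_6)$, $(\alpha_0,\alpha_6)$ and $(\alpha_4,\alpha_0)$ respectively. Put $k_{abc}=s_bs_as_cs_b$. By Lemma \ref{lem:A3}, $u$ is fixed by
\[
s_0,\quad s_4,\quad s_6,\quad k_{034},\quad k_{456}.
\]

\medskip
\noindent\underline{Case EVII.}
The birationally rigid orbits meeting $\g$ are $A_1$, $2A_1$ and $A_2+A_1$. Here $\alpha_1$ and $\alpha_2$ are compact, so $s_1u=s_2u=-u$. Suppose that $u\ne0$. Then there is a non-zero polynomial of degree $b'$ of the form $\alpha_0\alpha_4\alpha_6\,Q$, with $Q$ fixed by the five elements above and by $s_1,s_2$. Since $b'\in\{1,2,4\}$, $Q$ must be linear.

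It is then orthogonal to $\alpha_0,\alpha_1,\alpha_2,\alpha_4,\alpha_6$. As $k_{abc}\alpha_b=-(\alpha_a+\alpha_b+\alpha_c)$, it is also orthogonal to $\alpha_3$ and $\alpha_5$. So $Q=0$, a contradiction.

\medskip
\noindent\underline{Case EV.}
Now all simple roots of $C_+$ are non-compact. The chamber $s_2C_+$ ascends to $s_4C_+$ through the walls $(\alpha_4,\alpha_2)$. By Lemma \ref{lem:A3}, $u$ is also fixed by $s_2$, $k_{234}$ and $k_{032}$. Write the simple roots of the subsystem $D_6$ as
\[
(\alpha_6,\alpha_5,\alpha_4,\alpha_3,\alpha_2,\alpha_0)=(y_1-y_2,\ y_2-y_3,\ y_3-y_4,\ y_4-y_5,\ y_5-y_6,\ y_5+y_6).
\]
Then $s_6,s_4,s_2,k_{456},k_{234}$ generate the wreath product $S_2\wr S_3\subseteq S_6$. The element $s_0s_2$ changes the signs of $y_5,y_6$, and $k_{032}$ changes those of $y_4,y_6$. So $u$ is fixed by the group $\Gamma$ generated by $S_2\wr S_3$ and all even sign changes. It has order $2^9\cdot3$.

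The group $\Gamma$ contains six reflections. Hence $u=0$ for the five orbits in the table. The orbits $2A_2+A_1$ and $(A_3+A_1)'$ have one real form each. Two orbits remain.

\smallskip
\emph{The orbit $A_4+A_1$.}
We have $W/\{\pm1\}\cong\mathrm{Sp}_6(\mathbb F_2)$, and $\sigma_\OO=\phi_{512,11}$ is the Steinberg representation tensored with $\sgn$. As $-1\notin\Gamma$, the image of $\Gamma$ has order $2^9\cdot3$. It contains a Sylow $2$-subgroup, which is a Borel subgroup, with index $3$. So it is a parabolic subgroup with Levi factor $\mathrm{SL}_2(\mathbb F_2)$.

The restriction of the Steinberg representation to this subgroup is induced from the Steinberg representation of the Levi factor \cite[Proposition 6.3.3]{Ca}, which is irreducible of dimension two. By Frobenius reciprocity the restriction has no one-dimensional constituent. Therefore $u=0$.

\smallskip
\emph{The orbit $4A_1$.}
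There are two real forms. They are interchanged by an automorphism $\vartheta$ of $\g$ which is $-1$ on $\ft$. We have $\fk=\mathfrak{sl}_8(\C)$ and $\fp=\bigwedge^4\C^8$.

The product $\pi_K$ of the $28$ positive compact roots generates an irreducible representation of $W$ in its lowest degree \cite[\S11.2]{Ca}. The only representation with lowest degree $28$ is $\phi_{15,28}=\sigma_\OO$. So $\pi_K\in\sigma_\OO$. By Theorem \ref{thm:known}(b), $\Lambda_C(\pi_K)\ne0$ for every chamber $C\subseteq\ft$.

Take $C$ with the word $1111111$, so that only $\alpha_0$ is non-compact. In a suitable basis $\fn\cap\fp=v_8\wedge\bigwedge^3\C^7$, and $\vartheta$ maps this space to $\bigwedge^4\C^7$. Suppose that both real forms occur in $\Lambda_C(\pi_K)$. By Corollary \ref{cor:M} both partners meet $\fn\cap\fp$, and so both meet $\vartheta(\fn\cap\fp)$. Thus an element $\xi\in\OO\cap\fp$ is divisible by a vector and also lies in $\bigwedge^4H$ for a hyperplane $H$. The vector must lie in $H$. So $\xi$ is conjugate to an element of $v_8\wedge\bigwedge^3\C^6$, which lies in the Levi subalgebra of type $E_6$ obtained by omitting $\alpha_6$. This is impossible, since $4A_1$ is not a Bala--Carter label of $E_6$.

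Hence $\Lambda_C(\pi_K)$ is a non-zero multiple of the measure on one real form. Applying $\vartheta$ gives a limit formula for the other. \qed

\end{document}
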